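\documentclass[a4paper,english]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\E}{\mathbb{E}}
\allowdisplaybreaks

\title{Tight Bounds for Quantum Sketching of Schatten Norms\\ and the Operator Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $n\times n$ matrix $A$ arrives as a stream of additive updates. How many \emph{qubits} of memory are needed to approximate its Schatten $p$-norm in one pass? We answer this question up to logarithmic factors for every $p\in(0,\infty]$ and every constant approximation factor. For even $p$, Li and Woodruff (RANDOM, 2016) showed that the optimal linear sketch has dimension $\Theta(n^{2-4/p})$. We show that quantum memory does polynomially better. The optimal number of qubits is
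\[
\widetilde\Theta(\sqrt n)\quad\text{for }p=4,\qquad\qquad \widetilde\Theta\big(n^{2-8/(p+2)}\big)\quad\text{for }p=6,8,10,\dots
\]
For approximating the operator norm within a factor $\alpha=n^{o(1)}$, the classical bound $n^2/\alpha^4$ becomes $n^2/\alpha^{8-o(1)}$ up to logarithmic factors, and $\Omega(n^2/\alpha^8)$ qubits are necessary. In contrast, $n^2/\mathrm{polylog}(n)$ qubits are necessary for the nuclear norm and for every $p$ that is not an even integer. This extends a recent theorem of Yang from classical to quantum memory. Subspace embeddings require $\Omega(d^2/\eps^2)$ qubits. All of our lower bounds hold for one-way communication with shared entanglement.
\end{abstract}

\section{Introduction}

The memory needed to estimate a matrix norm from a stream has been studied for over a decade, as the matrix counterpart of the frequency moment problem~\cite{AMS}. In a \emph{turnstile stream}, a matrix $A$ starts at zero and its entries are increased or decreased in an arbitrary order. The standard tool is a \emph{linear sketch}, which stores $k$ random linear functions of the entries of $A$ and applies an arbitrary decoder at the end.

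For the Schatten norms $\|A\|_p=(\sum_i\sigma_i(A)^p)^{1/p}$ of an $n\times n$ matrix, the best $k$ is now known up to logarithmic factors. Li, Nguyen and Woodruff~\cite{LNW} gave a sketch with $k=O(n^{2-4/p})$ for even $p$. Andoni and Nguyen~\cite{AN} approximated the operator norm within a factor $\alpha$ with $k=O(n^2/\alpha^4)$. Li and Woodruff~\cite{LW} proved both bounds optimal, by hiding a random rank-one matrix in Gaussian noise. They also proved $k=\Omega(d^2/\eps^2)$ for a $(1+\eps)$-approximation to the operator norm of a $(d/\eps^2)\times d$ matrix, strengthening the subspace embedding bound of~\cite{NN}. Yang~\cite{Yang} recently settled the remaining exponents, including the nuclear norm, with the bound $k\ge n^2/\mathrm{polylog}(n)$ for all non-even $p$.

These are bounds on real linear measurements, and it was long unclear whether they say anything about memory. Gribelyuk, Lin, Woodruff, Yu and Zhou~\cite{GLWYZ} lifted such bounds to integer sketches. Jiang, Liu and Yu~\cite{JLY} converted classical turnstile algorithms into integer sketches, and Yang combined the two results to obtain a bound in bits. This route passes through a classical linear sketch, so it does not apply to quantum memory.

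Quantum memory can save space in a stream. This was first shown for specially designed problems~\cite{LeGall,GKKRW}, and later for triangle counting~\cite{Kal} and maximum directed cut~\cite{KPV}. For frequency moments, Montanaro~\cite{Mon} obtained savings with several passes. A related line of work estimates the spectrum of a density matrix from copies of the state, where Fanizza, O'Donnell and Wadhwa~\cite{FOW} proved a nearly quadratic lower bound. A streaming algorithm is not confined to preparing such copies. To our knowledge, it was not known whether one pass with quantum memory can beat linear sketching for any Schatten norm.

\subsection{Our Contributions}

We determine the one-pass quantum space complexity of every Schatten norm. The table gives the optimal space up to logarithmic factors. In the first three rows, $p$ and the approximation factor are arbitrary constants.

\begin{center}
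\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|c|l}
Problem & Bits & Qubits & Proved in\\\hline
$\|A\|_4$ & $n$ & $\sqrt n$ & Thm.~\ref{thm:four}, Cor.~\ref{cor:schatten}\\
$\|A\|_p$, $p=6,8,10,\dots$ & $n^{2-4/p}$ & $n^{2-8/(p+2)}$ & Thm.~\ref{thm:upper}, Cor.~\ref{cor:schatten}\\
$\|A\|_p$, $p$ not an even integer & $n^2$ & $n^2$ & Cor.~\ref{cor:schatten}\\
$\|A\|_{op}$ within $\alpha\le e^{\sqrt{\ln n}}$ & $n^2/\alpha^4$ & $n^2/\alpha^8$ & Cor.~\ref{cor:opupper}, \ref{cor:oplower}\\
$\|A\|_{op}$ within $1+\eps$, size $(d/\eps^2)\times d$ & $d^2/\eps^2$ & $d^2/\eps^2$ & Cor.~\ref{cor:ose}
\end{tabular}
\end{center}

For $p=2$, logarithmic space already suffices classically~\cite{AMS}. For every larger even $p$, quantum memory gives a polynomial saving. For example, the Schatten $6$-norm takes about $n$ qubits but $n^{4/3}$ bits. The separations hold against all classical streaming algorithms, linear or not, as we verify directly in Corollary~\ref{cor:classical}. As in the sketching model, we count only memory. We do not claim that our final measurements can be implemented in polynomial time.

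The algorithm stores $A$ in the phases of a superposition, in the manner of quantum fingerprints~\cite{BCWW}. With quadratic phases $e^{i\tau u^*Hu}$, where $H$ is the symmetric dilation of $A$, the stored state encodes a \emph{resolvent} of $H$, although every update is linear. Our main algorithmic lemma converts this state into a coherent state whose amplitude is that resolvent. Coherent states can be added and subtracted, and a finite difference of resolvents isolates a power $H^l$. One pass thus gives access to a quantity for which one would expect $l$ rounds of power iteration.

For the lower bounds, we reduce an $s$-qubit protocol to a state made of frequencies $\xi$ with $\|\xi\|_F=O(\sqrt s)$. Its distinguishing power is controlled by a factorization norm of a polynomial in $\xi-\xi'$. In a term of degree $2j$, a classical protocol loses a factor $\sqrt s/n$ a total of $j$ times. A majority argument shows that a quantum protocol loses it at least $j/2$ times. This is why $\alpha^4$ becomes $\alpha^8$. When $4$ divides $p$, the majority can be a tie, and a further interpolation argument gives the exact exponent. The hard instances are the spiked Gaussian matrices of~\cite{LW} and moment-matched spectra as in~\cite{WY,Yang}.

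\section{Preliminaries}

\subsection*{Notation.}
We write $\Ot$ and $\widetilde\Omega$ to hide factors polylogarithmic in $n$, and assume that $n$ is large. Positive constants $c,C$ may depend on fixed parameters and may change from line to line. The norms $\|A\|_F$ and $\|A\|_{op}$ are the cases $p=2$ and $p=\infty$ of $\|A\|_p$. For $p<1$, the function $\|A\|_p^p$ is subadditive. An $\alpha$-approximation to a norm is a number in $[\|A\|,\alpha\|A\|]$. A \emph{Gaussian matrix} has independent standard normal entries. The singular values of a real or complex $n\times d$ Gaussian matrix, $n\ge d$, lie within $C\sqrt d+t$ of $\sqrt n$ with probability $1-2e^{-ct^2}$, and one may take $C=1$ in the real case~\cite{Ver}.

\subsection*{Quantum streaming.}
Updates are integers. Their number and magnitude are bounded by a sufficiently large polynomial in $n$. An algorithm has $s$ qubits and a public random string. It applies a channel for each update, performs an arbitrary measurement at the end, and must succeed with probability $2/3$. Repetition reduces the error to $1/100$. The final state of our algorithms depends only on $A$ and the random string. Hence Newman's argument~\cite{New} replaces that string, nonuniformly, by $O(\log n)$ stored random bits. We describe the final measurement as a sequence of channels on larger spaces; their composition is still a measurement of the $s$ qubits.

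We use two facts repeatedly. Two families of vectors with the same inner products are related by an isometry of their spans. If a contraction maps a unit vector to within $\eta$ of another unit vector, then any completion of it to a channel does the same up to trace distance $O(\eta)$.

\subsection*{Schur functions.}
For a partition $\lambda$, let $|\lambda|$ be its size, $\ell(\lambda)$ its number of rows, and $f^\lambda$ its number of standard tableaux. Let $s_\lambda(X)$ and $e_j(X)$ be the Schur and elementary symmetric polynomials in the eigenvalues of $X$. Schur polynomials have nonnegative coefficients. We use the following facts~\cite{Mac}.
\begin{itemize}
\item $\det(I-X)^{-T}=\sum_\lambda s_\lambda(1^T)s_\lambda(X)$ and $e^{\tr X}=\sum_\lambda f^\lambda s_\lambda(X)/|\lambda|!$.
\item $s_\mu s_\nu$ is a nonnegative combination of $s_\lambda$ with $\max\{\ell(\mu),\ell(\nu)\}\le\ell(\lambda)\le\ell(\mu)+\ell(\nu)$. By Pieri's rule, $e_rs_\mu$ is the sum of the $s_\lambda$ for which $\lambda$ arises from $\mu$ by adding $r$ boxes in distinct rows.
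\item $s_\lambda(M^*M')=\tr(\pi_\lambda(M)^*\pi_\lambda(M'))$, where $\pi_\lambda$ is the polynomial representation indexed by $\lambda$. For a Haar unitary $U$ of size $k\ge\ell(\lambda)$, we have $\E s_\lambda(UYU^*X)=s_\lambda(Y)s_\lambda(X)/s_\lambda(1^k)$.
\end{itemize}

\subsection*{Factorization and Fock norms.}
For a function $F(\xi,\xi')$, let $\gamma_2(F)$ be the infimum of $\sup\|\phi\|\cdot\sup\|\phi'\|$ over Hilbert space factorizations $F(\xi,\xi')=\ip{\phi'(\xi')}{\phi(\xi)}$. This norm is submultiplicative under pointwise products, and is a standard tool in quantum communication~\cite{LS}. If $\Phi$ is a characteristic function, then $\gamma_2(\Phi(\xi-\xi'))\le1$.

The \emph{Fock norm} of an entire function $P(z)=\sum_\beta c_\beta z^\beta$ is given by
\[
\|P\|_\F^2=\sum_\beta\beta!\,|c_\beta|^2=\E|P(\Gamma)|^2,
\]
where $\Gamma$ is a standard complex Gaussian vector. If $P(z)=\ip{\mathcal T}{z^{\otimes j}}$, then $\|P\|_\F\le\sqrt{j!}\,\|\mathcal T\|_F$.

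\section{Quantum Sketching Upper Bound for Even $p$}

Our first lemma lets us work with states in an infinite-dimensional space and pay only for their smoothness.

\begin{lemma}\label{lem:sample}
Let $\omega\sim N(0,I_N)$ with $N=n^{O(1)}$, and let $\xi(\omega)\in\R^{n\times n}$ be polynomial in $\omega$. Regard $\psi_A(\omega)=e^{i\ip{\xi(\omega)}{A}}$ as a unit vector in $L^2(\omega)$. For an integer $k\ge1$ and $\eta\in(0,1)$, there is a one-pass sketch of $O(k\log n+\log(1/\eta))$ qubits from which a channel recovers $\psi_A$ up to trace distance $O(\eta)$, whenever $\E\|\nabla\psi_A\|_2^2\le\eta^2k$.
\end{lemma}
\begin{proof}
Let $h_1,\dots,h_m$ be the orthonormal Hermite polynomials of degree at most $k$, and let $P$ project onto their span. Then $m\le(N+1)^k$ and $\|\psi_A-P\psi_A\|^2\le\E\|\nabla\psi_A\|_2^2/k\le\eta^2$. Hypercontractivity gives $\E h_a^4\le9^k$.

Draw $K=\lceil9^km^2\eta^{-4}\rceil$ public samples $\omega_1,\dots,\omega_K$ and store
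\[
\varphi_A=K^{-1/2}\sum_{j=1}^K\psi_A(\omega_j)\,|j\rangle .
\]
Each update acts as a diagonal unitary. Define $V|j\rangle=K^{-1/2}\sum_ah_a(\omega_j)h_a$. The entries of $VV^*$ are empirical means of $h_ah_b$, and the coordinates of $V\varphi_A$ are empirical means of $h_a\psi_A$. Hence $\E\|VV^*-I\|_F^2\le\eta^4$ and $\E\|V\varphi_A-P\psi_A\|^2\le\eta^4$. Except with probability $2\eta^2$, the map $V/(1+\eta)$ is therefore a contraction that sends $\varphi_A$ to within $O(\eta)$ of $\psi_A$.
\end{proof}

Now fix a large integer $T$ and put $\gamma=T/8$. Define coefficients by the identities of symmetric functions
\[
\det(I-X)^{-T}=\sum_\lambda a_\lambda s_\lambda(X),\qquad
e^{\gamma\tr X}=\sum_\lambda b_\lambda s_\lambda(X),\qquad
\frac{\det(I-X)^{-T}}{e^{\gamma\tr X}}=\sum_\lambda c_\lambda s_\lambda(X).
\]
The $a_\lambda$ and $b_\lambda$ are nonnegative. The next lemma says that the same is true of $c_\lambda$ in the range that matters.

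\begin{lemma}\label{lem:positive}
There is an absolute constant $c_0>0$ such that $c_\lambda\ge0$ whenever $\ell(\lambda)\le2c_0T$.
\end{lemma}
\begin{proof}
Let $k=\lfloor2c_0T\rfloor$ and $W=GG^*$, where $G$ is a complex $k\times T$ Gaussian matrix. For small Hermitian $X$ of size $k$, unitary invariance gives
\[
\det(I-X)^{-T}e^{-\gamma\tr X}=\E e^{\tr((W-\gamma I)X)}
=\sum_{\ell(\lambda)\le k}\frac{f^\lambda\,\E s_\lambda(W-\gamma I)}{|\lambda|!\;s_\lambda(1^k)}\,s_\lambda(X).
\]
It remains to show that $\E s_\lambda(W-\gamma I)\ge0$. The eigenvalues $0\le w_1\le\dots\le w_k$ of $W$ have density $f$ proportional to $\prod_{i<j}(w_j-w_i)_+^2\prod_iw_i^{T-k}e^{-w_i}$. Each factor satisfies $f(x\vee y)f(x\wedge y)\ge f(x)f(y)$. By the FKG inequality~\cite{KR}, increasing functions of $w$ are nonnegatively correlated; for Wishart eigenvalues this goes back to~\cite{DH}.

Let $\mathcal E$ be the increasing event $\{w_1\ge2\gamma\}$. It has probability at least $1/2$ when $c_0$ is small. Let $F(w)$ be $s_\lambda$ evaluated at the numbers $\max\{w_i-\gamma,\gamma\}$. Then $F$ is increasing, $F\ge|s_\lambda(W-\gamma I)|$ everywhere, and $F=s_\lambda(W-\gamma I)$ on $\mathcal E$. Therefore
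\[
\E s_\lambda(W-\gamma I)\ge\E[F\cdot(2\cdot1_{\mathcal E}-1)]\ge(2\Pr(\mathcal E)-1)\E F\ge0.\qedhere
\]
\end{proof}

For nonnegative coefficients $k=(k_\lambda)$ and a square complex matrix $M$, let
\[
\Psi_k(M)=\bigoplus_\lambda\sqrt{k_\lambda}\,\pi_\lambda(M),\qquad\text{so that}\qquad
\ip{\Psi_k(M)}{\Psi_k(M')}=\sum_\lambda k_\lambda s_\lambda(M^*M').
\]
We identify a nonzero vector with the state it spans. The state $\Psi_b(M)$ is a coherent state: measuring $|\lambda|$ gives a Poisson variable of mean $\gamma\|M\|_F^2$.

\begin{lemma}\label{lem:convert}
There are an absolute constant $c_1>0$ and a channel that maps $\Psi_a(M)$ to within trace distance $2^{-\Omega(T)}$ of $\Psi_b(M)$, for every $M$ with $\|M\|_{op}<1$ and $\|M\|_F^2\le c_1T$.
\end{lemma}
\begin{proof}
Let $r=\lfloor c_0T\rfloor$ and $X=M^*M$. A partition with at least $r$ rows arises from some $\mu$ by adding $r$ boxes in distinct rows. By Pieri's rule, the sums of $s_\lambda(X)$, $a_\lambda$ and $b_\lambda$ over all $\lambda$ arising from a given $\mu$ are $e_r(X)s_\mu(X)$, $\binom Tra_\mu$ and $\gamma^rb_\mu/r!$. So for $k\in\{a,b\}$ and small $c_1$,
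\begin{equation}\label{eq:tail}
\sum_{\ell(\lambda)\ge r}k_\lambda s_\lambda(X)\le\frac{(T\|M\|_F^2)^r}{(r!)^2}\sum_\mu k_\mu s_\mu(X)\le2^{-r}\|\Psi_k(M)\|^2 .
\end{equation}
Let $c'_\lambda=c_\lambda$ if $\ell(\lambda)\le r$, and $c'_\lambda=0$ otherwise. Define $a'$ by $\sum a'_\lambda s_\lambda=(\sum b_\nu s_\nu)(\sum c'_\mu s_\mu)$. By Lemma~\ref{lem:positive} and the product rule for Schur functions, $c'$ and $a'$ are nonnegative, $c'\le a$, and
\[
a'_\lambda=a_\lambda\ \text{ if }\ell(\lambda)\le r,\qquad a'_\lambda\le a_\lambda\ \text{ if }\ell(\lambda)\le2r .
\]
Terms of $a'$ with $\ell(\lambda)>2r$ come only from $\nu$ with $\ell(\nu)>r$. By \eqref{eq:tail}, they carry at most a $2^{-r}$ fraction of $\|\Psi_{a'}(M)\|^2$. Hence $(1-2^{-r})\|\Psi_{a'}(M)\|^2\le\|\Psi_a(M)\|^2$. The vectors $\Psi_a(M)$ and $\Psi_{a'}(M)$ agree on $\ell(\lambda)\le r$, and this common part has squared norm at least $(1-2^{-r})\|\Psi_a(M)\|^2$. The two states are thus $2^{-\Omega(T)}$-close.

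Finally, the families $\Psi_{a'}(M)$ and $\Psi_b(M)\otimes\Psi_{c'}(M)$ have the same inner products. Apply the isometry between them and discard the second factor.
\end{proof}

We can now prove the main algorithmic result.

\begin{theorem}\label{thm:upper}
Fix $\eps>0$. There is $c>0$ such that, for every integer $2\le l\le c\log n$, a one-pass algorithm with $\Ot(n^{2-4/(l+1)})$ qubits computes a $(1+\eps)$-approximation to $\|A\|_{2l}$. In particular, $\Ot(n^{2-8/(p+2)})$ qubits suffice for even $p\ge4$.
\end{theorem}
\begin{proof}
Let $H=\left(\begin{smallmatrix}0&A\\A^T&0\end{smallmatrix}\right)$ and $T=\lceil C_0n^{(l-1)/(l+1)}\rceil$, with $C_0$ a large constant. Let $\eta$ be a small constant depending on $\eps$.

\emph{The stored state encodes a resolvent.} For independent standard complex Gaussians $u_1,\dots,u_T\in\C^{2n}$, put
\[
\psi^\tau_H=\exp\Big(i\tau\sum_{j=1}^Tu_j^*Hu_j\Big),\qquad M_\tau=i\tau H(I-i\tau H)^{-1}.
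\]
Then $\ip{\psi^\tau_H}{\psi^\tau_{H'}}=\det(I+i\tau(H-H'))^{-T}$. Also $\|M_\tau\|_{op}<1$, and
\[
I-M_\tau^*M'_\tau=(I+i\tau H)^{-1}\big(I+i\tau(H-H')\big)(I-i\tau H')^{-1}.
\]
So $\det(I-i\tau H)^T\psi^\tau_H$ and $\Psi_a(M_\tau)$ have the same inner products as $H$ varies, and an isometry turns $\psi^\tau_H$ into $\Psi_a(M_\tau)$. Suppose that
\begin{equation}\label{eq:budget}
l^2\tau^2\|H\|_F^2\le c_1T .
\end{equation}
For $g=1,\dots,l$ we then have $\E\|\nabla\psi_H^{g\tau}\|_2^2=O(T^2)$ and $\|M_{g\tau}\|_F^2\le c_1T$. Lemmas~\ref{lem:sample} and~\ref{lem:convert} produce $\Psi_b(M_{g\tau})$ from $\Ot(T^2)$ qubits, with error $O(\log^{-4}n)$.

\emph{Taking a finite difference.} With $z_g=(-1)^{l-g}\binom lg/l!$, we have the partial fraction identity
\[
F(x):=\frac{(ix)^l}{\prod_{g=1}^l(1-igx)}=\sum_{g=1}^lz_g\,\frac{igx}{1-igx}.
\]
For a real orthogonal matrix $O$, the families $\bigotimes_g\Psi_b(N_g)$ and $\bigotimes_g\Psi_b(\sum_hO_{gh}N_h)$ have the same inner products. Choose $O$ with first row $z/\|z\|_2$. This gives us $\Psi_b(F(\tau H)/\|z\|_2)$, and hence a Poisson variable of mean
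\[
\mu=\kappa\|F(\tau H)\|_F^2,\qquad\text{where }\kappa=\gamma/\|z\|_2^2\ge\gamma\,(l!)^2/4^l\ge\gamma\,(l/2e)^{2l}.
\]
Put $w=\kappa^{1/2l}\tau\|H\|_{2l}$ and $\beta=l^2\kappa^{-1/l}\le30\gamma^{-1/l}$. Since $\gamma\ge n^{1/3}$, we have $\beta\le\eta$ when $c$ is small. From $l^2\tau^2\|H\|_{op}^2\le\beta w^2$ we obtain
\begin{equation}\label{eq:mu}
\frac{w^2}{1+\eta w^2}\le\mu^{1/l}\le w^2 .
\end{equation}
If $w\le2$, then H\"older's inequality gives
\[
l^2\tau^2\|H\|_F^2\le4\beta(2n)^{1-1/l}=O(T^{-1/l}n^{1-1/l})=O(T/C_0),
\]
so \eqref{eq:budget} holds.

\emph{Finding the scale.} Run $O(\log n)$ independent copies of this experiment for each power $\tau$ of $1+\eta$ in $[n^{-C},n^C]$. Inspect the scales in increasing order, and stop when at least half of the Poisson variables at a scale are nonzero. With probability $1-o(1)$, at all scales with $w\le2$ this fraction is within $\eta$ of $1-e^{-\mu}$. By \eqref{eq:mu}, we stop at $w=(\ln2)^{1/2l}(1\pm O(\eta))$, which determines $\|H\|_{2l}=2^{1/2l}\|A\|_{2l}$. If we never stop, we output $0$. The total memory is $\Ot(T^2)$.
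\end{proof}

For $p=4$, a different measurement does better.

\begin{theorem}\label{thm:four}
For fixed $\eps>0$, a one-pass algorithm with $\Ot(\sqrt n)$ qubits computes a $(1+\eps)$-approximation to $\|A\|_4$.
\end{theorem}
\begin{proof}
Let $\psi=e^{i\tau u^TAv}$ for independent $u,v\sim N(0,I_n)$, and let $w=\tau^4\|A\|_4^4$. If $w\le2$, then $\E\|\nabla\psi\|_2^2=2\tau^2\|A\|_F^2=O(\sqrt n)$, so Lemma~\ref{lem:sample} supplies $\psi$ from $\Ot(\sqrt n)$ qubits.

We measure $D=N_u-N_v$, where $N_u=u\cdot\nabla_u-\Delta_u$ is the Hermite degree in $u$. This observable is invariant under rotations of $u$ and of $v$. So for the analysis we may take $\tau A$ diagonal, with entries $x_j\ge0$. With $q=\sum_jx_j^2(v_j^2-u_j^2)$, differentiation gives
\[
D\psi=q\psi,\qquad
D^2\psi=\Big(q^2-2\sum_jx_j^2(u_j^2+v_j^2-2)+8i\sum_jx_j^3u_jv_j\Big)\psi .
\]
Thus the outcome satisfies $\E D^2=\E q^2=4w$ and $\E D^4=O(w+w^2)$. A median of means over $O(\log n)$ copies estimates $w\le2$ to any constant additive error, with failure probability $1/n$. Scan the scales $\tau$ as before, and stop when the estimate first exceeds $1$.
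\end{proof}

\begin{corollary}[Operator norm, upper bound]\label{cor:opupper}
For $1<\alpha\le n^{1/4}$, an $\alpha$-approximation to $\|A\|_{op}$ can be computed in one pass with $\Ot(n^2\alpha^{-8+32\log_n\alpha})$ qubits. This is $\Ot(n^2/\alpha^8)$ for $\alpha\le e^{\sqrt{\ln n}}$.
\end{corollary}
\begin{proof}
If $\alpha$ is below a large constant, store $A$. Otherwise let $x=\ln(\alpha/2)$ and $l=\lceil\ln n/2x\rceil$, so that $2\le l\le c\log n$. A $2$-approximation to $\|A\|_{2l}$ is an $\alpha$-approximation to $\|A\|_{op}$. Apply Theorem~\ref{thm:upper}, noting that $4\ln n/(l+1)\ge8x/(1+4x/\ln n)\ge8x-32x^2/\ln n$.
\end{proof}

\section{Quantum Sketching Lower Bound}

In this section Alice and Bob hold $n\times d$ integer matrices with polynomially bounded entries, where $n\ge d$. They share an entangled state. Alice sends $s\ge1$ qubits, and Bob approximates the norm of the difference of their matrices with error probability $1/100$. A streaming algorithm yields such a protocol.

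Put $r=100\sqrt s$ and $\theta=r/\sqrt{nd}$. We may assume $\theta\le1$, since otherwise every bound below holds. The variables $\xi,\xi'$ range over the real $n\times d$ matrices of Frobenius norm at most $r$, and we write
\[
\delta=\xi-\xi',\qquad \tn{F}=\gamma_2\big(F(\xi,\xi')\,e^{-\|\delta\|_F^2/2}\big).
\]
Multiplying $F$ by a characteristic function of $\delta$ does not increase $\tn F$.

Let $S_0,S_1$ be symmetrically distributed random matrices whose entries are polynomially bounded with probability $1-o(1)$. Let $G$ be an independent Gaussian matrix. We call $S_0,S_1$ \emph{$\alpha$-separated} if, for some $b\ge1$, each of the events $\|\sqrt2G+S_0\|\le b$ and $\|\sqrt2G+S_1\|\ge(\alpha+1/n)b$ has probability at least $0.9$. Here $\alpha\le n$.

\begin{lemma}\label{lem:reduce}
Let $S_0,S_1$ be $\alpha$-separated, with characteristic functions $\Phi_0,\Phi_1$. If an $s$-qubit protocol computes an $\alpha$-approximation, then $\tn{\Phi_0(\delta)-\Phi_1(\delta)}\ge1/2$.
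\end{lemma}
\begin{proof}
Let $K$ be a large polynomial in $n$. Let $Y$ be uniform on the torus $(\R/K\mathbb Z)^{n\times d}$, and let $X=Y-Z$, where $Z$ is $\sqrt2G+S_0$ or $\sqrt2G+S_1$. Give the players $\lfloor KX\rfloor$ and $\lfloor KY\rfloor$, using representatives in $[0,K)$. With probability $1-o(1)$, the difference is $KZ$ up to entries of size at most $1$. So Bob distinguishes the two cases with advantage at least $3/4$.

Let $\rho(x)$ be Bob's state when $X=x$, including his half of the entanglement. Mixing in a little of the identity, we may assume that it is uniformly positive definite. Integrals below are averages over the torus, and $\mathsf S$ is von Neumann entropy. Bob's half is independent of $x$, so $\mathsf S(\int\rho)-\int\mathsf S(\rho)\le2s\ln2$; see~\cite{CDNT}. Let $\rho_t$ be the convolution of $\rho$ with Gaussian noise of variance $t$. Integration by parts gives the de Bruijn identity, and then
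\[
\frac d{dt}\int\mathsf S(\rho_t)=\frac12\int\sum_j\tr(\partial_j\rho_t\,\partial_j\ln\rho_t)\ge2\int\sum_j\|\partial_j\sqrt{\rho_t}\|_F^2 .
\]
The inequality follows in an eigenbasis of $\rho_t$ from $(\ln x-\ln y)/(x-y)\ge4/(\sqrt x+\sqrt y)^2$. Since $\int\mathsf S(\rho_1)\le\mathsf S(\int\rho)$, there is $t\in(0,1)$ for which $\psi=\sqrt{\rho_t}$ satisfies $\int\|\nabla\psi\|_F^2\le s$.

The matrix-valued function $\psi$ is a unit vector in $L^2$. Write its Fourier series as $\sum_\xi\psi_\xi$, with $\psi_\xi(y)=\hat\psi(\xi)e^{i\ip\xi y}$. Then $\sum\|\xi\|_F^2\|\psi_\xi\|^2\le s$, so deleting the frequencies with $\|\xi\|_F>r$ changes $\psi$ by at most $1/100$.

Remove noise of variance $t$ from $Z$ and call the rest $Z'$. Given $Z'$, Bob accepts with probability $\ip{\psi(\cdot-Z')}{B\psi(\cdot-Z')}$, where $B$ multiplies by his measurement operator $0\preceq B(y)\preceq I$. Define
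\[
\Lambda(F)=\sum_{\|\xi\|_F,\|\xi'\|_F\le r}F(\xi,\xi')\,e^{-(2-t)\|\delta\|_F^2/2}\,\ip{\psi_{\xi'}}{B\psi_\xi}.
\]
Averaging over $Z'$, the acceptance probabilities are within $2/100$ of $\Lambda(\Phi_0)$ and $\Lambda(\Phi_1)$. Hence
\begin{equation}\label{eq:Lambda}
|\Lambda(\Phi_0-\Phi_1)|\ge1/2 .
\end{equation}
If $F\,e^{-(2-t)\|\delta\|_F^2/2}=\ip{\phi'(\xi')}{\phi(\xi)}$, then $\Lambda(F)=\ip{\sum\psi_{\xi'}\otimes\phi'(\xi')}{(B\otimes I)\sum\psi_\xi\otimes\phi(\xi)}$. The $\psi_\xi$ are orthogonal, so $|\Lambda(F)|\le\tn F$.
\end{proof}

\begin{lemma}\label{lem:fock}
If $F(\xi,\xi')=P_\xi(\delta)$ for entire functions $P_\xi$, then $\tn F\le\sup_\xi\|P_\xi\|_\F$. The same holds with $\xi'$ in place of $\xi$.
\end{lemma}
\begin{proof}
The Hermite polynomials $\mathrm{He}_\beta(G)$ are orthogonal with squared norm $\beta!$, and
\begin{equation}\label{eq:hermite}
\E\big[i^{|\beta|}\mathrm{He}_\beta(G)\,e^{-i\ip\delta G}\big]=\delta^\beta e^{-\|\delta\|_F^2/2}.
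\end{equation}
If $P_\xi=\sum c_\beta\delta^\beta$, take $\phi(\xi)=e^{-i\ip\xi G}\sum i^{|\beta|}c_\beta\mathrm{He}_\beta(G)$ and $\phi'(\xi')=e^{-i\ip{\xi'}G}$ in $L^2(G)$.
\end{proof}

A \emph{spike of strength $a$} is a matrix $\sqrt a\,(uv^T+u'v'^T)$, where the four vectors are independent standard Gaussians. Its characteristic function is $\det(I+a\delta^T\delta)^{-1}$. We will clear denominators, so we need to bound products of determinants. This is the main result of the section.

\begin{theorem}\label{thm:det}
Let $a_1,\dots,a_K\ge0$ have sum $a$, where $K\le n$. Let $P_j$ be the part of $\prod_k\det(I+a_k\delta^T\delta)$ of degree $2j$ in $\delta$. For an absolute constant $C$ and all $j\ge1$,
\[
\tn{P_j}\le\big(Ca\sqrt{nd}\big)^j\,\theta^{\lceil j/2\rceil}.
\]
\end{theorem}
\begin{proof}
We may assume $j\le Kd\le nd$. For complex matrices $x,y$, let
\[
Q(x,y)=\sum_{j_1+\dots+j_K=j}\ \prod_ka_k^{j_k}e_{j_k}(x^Ty),
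\]
so that $P_j=Q(\delta,\delta)$. Let $\Pi_m$ be the orthogonal projection that antisymmetrizes the $m$ row indices of a tensor. With the bilinear pairing,
\begin{equation}\label{eq:wedge}
e_m(x^Ty)=\ip{\Pi_mx^{\otimes m}}{y^{\otimes m}},\qquad\|\Pi_mx^{\otimes m}\|_F^2=e_m(xx^*)\le\|x\|_F^{2m}/m!.
\end{equation}
By the multinomial theorem,
\[
\|Q(x,\cdot)\|_\F\le\sum\sqrt{\frac{j!}{j_1!\cdots j_K!}}\ \prod_ka_k^{j_k}\,\|x\|_F^j\le(a\|x\|_F)^j .
\]
Let $\Gamma,\Gamma'$ be independent complex Gaussian matrices, and let $\|h\|_F\le2\sqrt{nd}$. The mean value property gives $Q(\Gamma+h,\Gamma)=\E_{\Gamma'}Q(\Gamma+\Gamma'+h,\Gamma-\Gamma')$. The matrices $\Gamma\pm\Gamma'$ are independent, and $\E\|\Gamma\|_F^{2j}\le(nd+j)^j$. By Jensen's inequality,
\begin{equation}\label{eq:shift}
\|\delta\mapsto Q(\delta+h,\delta)\|_\F^2\le(2a^2)^j\,\E\|\sqrt2\,\Gamma+h\|_F^{2j}\le\big(Ca\sqrt{nd}\big)^{2j}.
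\end{equation}

Now expand only the first argument: $P_j=Q(\xi-\xi',\delta)=\sum_{m=0}^jR_m$, where $R_m$ is the coefficient of $\zeta^m$ in
\[
Q(\zeta\xi-\xi',\delta)=Q(\delta+(\zeta-1)\xi,\delta).
\]
On the circle $|\zeta|=1/\theta$ we have $\|(\zeta-1)\xi\|_F\le2\sqrt{nd}$. Cauchy's formula, \eqref{eq:shift} and Lemma~\ref{lem:fock} give $\tn{R_m}\le(Ca\sqrt{nd})^j\theta^m$. But $R_m$ is also the coefficient of $\zeta^{j-m}$ in $Q(\delta-(\zeta-1)\xi',\delta)$, so the same bound holds with $\theta^{j-m}$. Use the larger exponent for each $m$ and sum.
\end{proof}

For even $j$, the term $m=j/2$ is a tie. The next lemma gains a further factor $\sqrt\theta$ for a single trace. It is needed only for $p=8,12,16,\dots$

\begin{lemma}\label{lem:tie}
Let $d=n$, and let $m\ge4$ be a fixed even integer. Then $\tn{\tr(\delta^T\delta)^m}=\Ot(n^m\theta^{(m+1)/2})$.
\end{lemma}
\begin{proof}
Let $L=\frac1{\sqrt2}\left(\begin{smallmatrix}0&\xi\\\xi^T&0\end{smallmatrix}\right)$, define $R$ likewise from $\xi'$, and put $\Delta=L-R$. It suffices to bound $\tr\Delta^{2m}$. Note that $\|L\|_F,\|R\|_F\le r\le n$.

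\emph{Weights.} A \emph{left expansion} of a matrix function $X(\xi,\xi')$ writes it as a sum or integral of products $B_0\Delta B_1\cdots\Delta B_k$, where the blocks $B_j$ depend only on $\xi$. Its $\kappa$-weight is the corresponding sum or integral of $\kappa^k\sqrt{k!}\prod_j\|B_j\|_F$. Write $X\prec_Lw$ if, for each fixed $\kappa$, some left expansion has $\kappa$-weight $\Ot(w)$, uniformly in $\xi$. Define $\prec_R$ in the same way using $\xi'$. We have three rules, and their mirror images.
\begin{enumerate}
\item $I\prec_L\sqrt n$, $L\prec_Lr$, and $R=L-I\Delta I\prec_Ln$.
\item If $X\prec_Lw$ and $X'\prec_Lw'$, then $X\Delta X'\prec_Lww'$. This uses $(k+k'+1)!\le4^{k+k'+1}k!\,k'!$.
\item If $X\prec_Lw$, then $\tn{\tr(X\Delta)}=\Ot(w)$. Indeed, the multilinear form $\tr(B_0\Delta_0\cdots B_k\Delta_k)$ has Frobenius norm $\prod_j\|B_j\|_F$, so Lemma~\ref{lem:fock} applies.
\end{enumerate}
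Expanding every second factor of $\Delta^{2m}$ gives $2^m$ terms $\pm\tr(X_1\Delta\cdots X_m\Delta)$ with $X_j\in\{L,R\}$. If one letter occurs more than $m/2$ times, the rules give the bound $\Ot(n^m\theta^{m/2+1})$. Otherwise each letter occurs $m/2\ge2$ times, and the cyclic word contains two disjoint adjacent pairs of unequal letters. Each pair gives a factor $L\Delta R$ or $R\Delta L$, which we call a \emph{site}. Transposition preserves weights, so it is enough to analyze $S=L\Delta R$.

\emph{Splitting a site.} For $0<t\le1/r$, let $M_t=e^{-tLR}L$ and $\lambda_t=\min\{r,t^{-1/2}\}$. Since $LR=L^2-L\Delta$, the Dyson series is
\[
M_t=\sum_{k\ge0}\frac{t^k}{k!}\,\E_\tau\big[B(\tau_0)\Delta B(\tau_1)\cdots\Delta B(\tau_k)\big],\qquad B(\tau)=e^{-\tau L^2}L,
\]
where $\tau$ is uniform on the simplex $\tau_0+\dots+\tau_k=t$. We have $\|B(\tau)L^j\|_F\le r\lambda_\tau^j$ for $j\le2$, and $B(\tau)B(\tau')=B(\tau+\tau')L$. For $k\ge1$, each $\tau_j$ has density at most $k/t$, so $\E\lambda_{\tau_j}^2=O((k+1)\lambda_t^2\log n)$ for every $k$. The series $\sum_k(k+1)(\kappa tr)^k/\sqrt{k!}$ is bounded. With Cauchy--Schwarz, this gives
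\begin{equation}\label{eq:dyson}
L^aM_tL^b\prec_Lr\lambda_t^{a+b}\quad(a+b\le2),\qquad M_t^2L^b\prec_Lr\lambda_t^{1+b}\quad(b\le1).
\end{equation}
Now let $1/n\le t\le1/r$, and define
\[
L_t=L-e^{-tLR}L,\qquad R_t=R-e^{-tRL}R=\int_0^tRM_\tau R\,d\tau,\qquad S_t=L_t\Delta R_t .
\]
Both $L_t$ and $R_t$ are symmetric, and they are exchanged by swapping $\xi$ and $\xi'$. By \eqref{eq:dyson}, $L_t\prec_Lr$. Substituting $R=L-\Delta$ twice gives $RM_\tau R\prec_Lr(\lambda_\tau^2+\sqrt n\,\lambda_\tau+n)$, and integrating gives $R_t\prec_Lrnt$. By symmetry,
\begin{equation}\label{eq:heavy}
S_t\prec_Lrn\cdot tr\qquad\text{and}\qquad S_t\prec_Rrn\cdot tr .
\end{equation}
The identity $LR_t=L_tR$ yields
\begin{equation}\label{eq:light}
S-S_t=(L^2-L_t^2)R-L(R^2-R_t^2).
\end{equation}
Here $L^2-L_t^2=LM_t+M_tL-M_t^2$. By \eqref{eq:dyson}, the first term of \eqref{eq:light} is $\prec_Lr\lambda_t(\lambda_t+\sqrt n)$, and hence $\prec_Lrn\,(tn)^{-1/2}$. The second term satisfies the same bound with $\prec_R$.

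\emph{Combining two sites.} Let $S^{(-1)}=S$, and let $S^{(k)}=S_t$ at $t=2^{-k}/r$ for $0\le k\le k_*=\lfloor\log_2(n/r)\rfloor$. By \eqref{eq:heavy}, $S^{(k)}$ has weight $rn2^{-k}$ on both sides. By \eqref{eq:light}, $S^{(k-1)}-S^{(k)}$ is a term of left weight $rn2^{k/2}\sqrt\theta$ plus a term of the same right weight.

Our trace is a bilinear function $\mathcal B(S,\tilde S)$ of its two sites, and it telescopes:
\[
\mathcal B(S,\tilde S)=\mathcal B(S^{(k_*)},\tilde S^{(k_*)})+\sum_{k=0}^{k_*}\Big[\mathcal B(S^{(k-1)}-S^{(k)},\tilde S^{(k-1)})+\mathcal B(S^{(k)},\tilde S^{(k-1)}-\tilde S^{(k)})\Big].
\]
The other $m-4$ letters have total weight $(rn)^{m/2-2}$ on both sides. In each term we use the side on which the difference is small. The rules then give
\[
\tn{\mathcal B(S,\tilde S)}=\Ot\Big((rn)^{m/2}\big(\theta^2+\textstyle\sum_k2^{-k/2}\sqrt\theta\big)\Big)=\Ot(n^m\theta^{(m+1)/2}).\qedhere
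\]
\end{proof}

We turn to the applications. First take $S_0=0$, and let $S_1$ be one spike of strength $a$. Then $\Phi_0-\Phi_1=\Phi_1\cdot(\det(I+a\delta^T\delta)-1)$, so Theorem~\ref{thm:det} gives $\tn{\Phi_0-\Phi_1}\le\sum_{j\ge1}(Ca\sqrt{nd\,\theta})^j$. If the pair is $\alpha$-separated, Lemma~\ref{lem:reduce} forces
\begin{equation}\label{eq:spike}
s=\Omega\big(nd\cdot\min\{1,(a^2nd)^{-2}\}\big).
\end{equation}
When $d=n$, with probability $1-o(1)$ we have $\|\sqrt2G\|_{op}\le3\sqrt n$ and $\|S_1\|_{op}\ge n\sqrt a/2$. So for $2\le p\le\infty$, the pair is $\alpha$-separated in $\|\cdot\|_p$ when
\begin{equation}\label{eq:strength}
a=C\alpha^2n^{2/p-1}.
\end{equation}

\begin{corollary}[Operator norm, lower bound]\label{cor:oplower}
For $1<\alpha\le n^{1/4}$, an $\alpha$-approximation to the operator norm of an $n\times n$ matrix requires $\Omega(n^2/\alpha^8)$ qubits.
\end{corollary}
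\begin{proof}
Substitute \eqref{eq:strength} with $p=\infty$ into \eqref{eq:spike}.
\end{proof}

\begin{corollary}[Subspace embeddings]\label{cor:ose}
For $\eps\in(0,1/3)$, a $(1+\eps)$-approximation to the operator norm of a $\lceil d/\eps^2\rceil\times d$ matrix requires $\Omega(d^2/\eps^2)$ qubits. The same holds for producing a subspace embedding of distortion $1+\eps$.
\end{corollary}
\begin{proof}
We use the parameters of~\cite{LW}: $n=\lceil d/\eps^2\rceil$ and $a=C'\eps/d$. With probability $0.9$, $\|\sqrt2G\|_{op}\le\sqrt{2n}(1+C\eps)$. Given $v$ and $v'$, the vector $(\sqrt2G+S_1)v/\|v\|_2$ has independent centered normal entries of variance at least $2+a\|v\|_2^2$. With probability $0.9$, its length is at least $\sqrt{n(2+cC'\eps)}\,\max\{c,1-C\eps\}$. For a large constant $C'$, this exceeds the first bound by a factor $1+2\eps$. Since $a^2nd=O(1)$, \eqref{eq:spike} gives $s=\Omega(nd)$. A subspace embedding determines the operator norm within its distortion.
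\end{proof}

For finite $p$ we use many spikes, with strengths drawn from the following laws.

\begin{lemma}\label{lem:moments}
Fix $p>0$ and $\Gamma>1$, and let $q=\lceil p/2\rceil-1$. Let $J\ge0$ be an integer, with $J=0$ if $p$ is even. There are probability measures $\nu_0,\nu_1$ on a set of $q+J+2$ points of $[0,C(J+1)^C]$ whose moments agree up to order $q+J$, such that
\[
\int x^{p/2}d\nu_1\ge\max\Big\{c,\ \Gamma\int x^{p/2}d\nu_0\Big\}.
\]
The constants do not depend on $J$. If $J=0$, the masses are rational.
\end{lemma}
\begin{proof}
Take the points $0,\eta,\dots,q\eta$, the point $1$, and the points $Bk^\beta$ for $1\le k\le J$. Here $\eta$ is a small rational number and $B$ is large. When $J>0$, choose $\beta\ge2$ with $\beta(q+1-p/2)\ge2$. The divided difference weights $w(x)\propto1/\prod_{y\ne x}(x-y)$ annihilate polynomials of degree at most $q+J$. Normalize them by $w(1)=1$.

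At a small point, $|w(x)|\le2\eta^{-q}$. At $x=Bk^\beta$,
\[
|w(x)|\le\Big(\frac2x\Big)^{q+1}\prod_{j\le J,\,j\ne k}\big|1-(k/j)^\beta\big|^{-1}\le2\Big(\frac2x\Big)^{q+1},
\]
because the product decreases in $\beta$ and equals $2(J!)^2/((J-k)!\,(J+k)!)$ at $\beta=2$. Hence $\sum_x|w(x)|=O(\eta^{-q})$, and
\[
\sum_{x\ne1}|w(x)|\,x^{p/2}=O\big(\eta^{p/2-q}+1_{J>0}\,B^{p/2-q-1}\big)\le1/\Gamma
\]
for suitable constants $\eta$ and $B$. Let $\nu_1$ and $\nu_0$ be the normalized positive and negative parts of $w$.
\end{proof}

\begin{corollary}[Schatten norms]\label{cor:schatten}
Fix $0<p<\infty$ and $\alpha>1$. The number of qubits needed for an $\alpha$-approximation to $\|A\|_p$, for $n\times n$ matrices $A$, is
\begin{enumerate}
\item[(a)] $\Omega(\sqrt n)$ if $p=4$;
\item[(b)] $\widetilde\Omega(n^{2-8/(p+2)})$ if $p\ge6$ is an even integer;
\item[(c)] $\widetilde\Omega(n^2)$ if $p$ is not an even integer.
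\end{enumerate}
\end{corollary}
\begin{proof}
(a) Use one spike, with $a=O(n^{-1/2})$ from \eqref{eq:strength}. For $\phi(\xi)=e^{-i\ip\xi{S_1}}$ we have $\Phi_1(\delta)=\ip{\phi(\xi')}{\phi(\xi)}$ and $\|\phi(\xi)-1\|^2\le2ar^2$. So $\tn{\Phi_0-\Phi_1}\le2r\sqrt{2a}$, and Lemma~\ref{lem:reduce} gives $s=\Omega(1/a)$.

For (b) and (c), let $S_0$ and $S_1$ be sums of $N$ independent spikes of strengths $zx_k/n$. Here $N=\Theta(n)$, $N\le n/100$, and $z$ is a large constant. The numbers $x_k$ will follow $\nu_0$ or $\nu_1$, with $J=O(\log n)$. Each sum has the form $U\Sigma V^T$, where $U,V$ are $n\times2N$ Gaussian matrices. With probability $1-o(1)$, their singular values lie in $[\sqrt n/2,2\sqrt n]$. So, for $b=0,1$, up to factors depending only on $p$,
\[
\|S_b\|_p^p\asymp(zn)^{p/2}\sum_kx_k^{p/2}=(zn)^{p/2}N\Big(\int x^{p/2}d\nu_b+o(1)\Big).
\]
The noise has $\|\sqrt2G\|_p^p=O(n^{1+p/2})$. The pair is therefore $\alpha$-separated if we choose $\Gamma$ and then $z$ large enough. Write $D_x=\det(I+zx\,\delta^T\delta/n)$.

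(c) Take $J=\lceil2\log_2n\rceil$ and draw the $x_k$ independently. Then $\Phi_b=\varphi_b^N$ with $\varphi_b=\int D_x^{-1}d\nu_b$. Telescoping gives $\tn{\Phi_0-\Phi_1}\le N\tn{\varphi_0-\varphi_1}$. With sums and products over the points of Lemma~\ref{lem:moments},
\[
\varphi_0-\varphi_1=\prod_xD_x^{-1}\cdot\sum_x(\nu_0-\nu_1)(x)\prod_{y\ne x}D_y .
\]
The first factor is a characteristic function. The second is a polynomial, and it has no terms of degree at most $2J$ because the moments agree. The strengths in each product sum to $\Ot(1/n)$. Theorem~\ref{thm:det} gives $\tn{\varphi_0-\varphi_1}\le2\sum_{j>J}(\sqrt\theta\log^Cn)^j$. This is $O(n^{-2})$ unless $\theta=\widetilde\Omega(1)$, so Lemma~\ref{lem:reduce} gives $s=\widetilde\Omega(n^2)$.

(b) Let $m=p/2$ and $J=0$. The masses are rational, so $\nu_0,\nu_1$ are uniform on multisets $\mathcal A_0,\mathcal A_1$ of the same constant size $K$. Let the $x_k$ consist of $N/K$ copies of $\mathcal A_b$, and put $E_b=\prod_{x\in\mathcal A_b}D_x$. Since $E_0^{-1}-E_1^{-1}=E_0^{-1}E_1^{-1}(E_1-E_0)$, telescoping gives $\tn{\Phi_0-\Phi_1}\le n\tn{E_1-E_0}$. As formal series,
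\[
\ln E_b=\sum_{j\ge1}\frac{(-1)^{j-1}}j\Big(\frac zn\Big)^j\Big(\sum_{x\in\mathcal A_b}x^j\Big)\tr(\delta^T\delta)^j ,
\]
and the power sums agree for $j<m$. So $E_1-E_0$ is a constant multiple of $n^{-m}\tr(\delta^T\delta)^m$ plus terms of higher degree. The leading term has norm $\Ot(\theta^{(m+1)/2})$, by Theorem~\ref{thm:det} for odd $m$ and by Lemma~\ref{lem:tie} for even $m$. The other terms contribute $\sum_{j>m}C^j\theta^{\lceil j/2\rceil}=O(\theta^{(m+1)/2})$ when $\theta$ is below a small constant. By Lemma~\ref{lem:reduce}, $\theta=\widetilde\Omega(n^{-2/(m+1)})$. Hence $s=\widetilde\Omega(n^{2-4/(m+1)})$.
\end{proof}

Finally, we check that the bounds of~\cite{LW} hold for all classical algorithms. This makes the quantum advantage unconditional.

\begin{corollary}[Classical algorithms]\label{cor:classical}
For $2<p\le\infty$ and $1<\alpha\le n^{1/4}$, a classical one-way protocol that computes an $\alpha$-approximation to $\|A\|_p$ needs $\Omega(n^{2-4/p}/\alpha^4)$ bits.
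\end{corollary}
\begin{proof}
Use one spike with strength \eqref{eq:strength}, and fix the random string by averaging. In the proof of Lemma~\ref{lem:reduce}, $\psi$ and $B$ are now diagonal, with entries $\psi^\mu$ and $B^\mu$ indexed by messages $\mu$. By \eqref{eq:wedge},
\[
e_j(\delta^T\delta)=\sum_{m=0}^j(-1)^{j-m}\binom jm\big\langle\Pi_m\xi^{\otimes m}\otimes\Pi_{j-m}\xi'^{\otimes(j-m)},\ \Pi_j\delta^{\otimes j}\big\rangle .
\]
By \eqref{eq:hermite}, $\Pi_j\delta^{\otimes j}e^{-\|\delta\|_F^2/2}=\E[\mathcal We^{-i\ip\delta G}]$ for a random tensor $\mathcal W$ with $\E|\ip{\mathcal T}{\mathcal W}|\le\sqrt{j!}\,\|\mathcal T\|_F$ for each fixed $\mathcal T$. Let $U_m^\mu(y)=\sum_{\|\xi\|_F\le r}\psi_\xi^\mu(y)\,\Pi_m\xi^{\otimes m}$. Parseval's identity and \eqref{eq:wedge} give $\sum_\mu\int\|U_m^\mu\|_F^2\le r^{2m}/m!$.

The $m$-th term of $\Lambda(\Phi_1e_j(\delta^T\delta))$ equals
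\[
\pm\binom jm\,\E\sum_\mu\int B^\mu(y+Z')\,\big\langle U_m^\mu(y)\otimes\overline{U_{j-m}^\mu(y)},\ \mathcal W\big\rangle\,dy ,
\]
where $Z'$ is the sum of $G$, the spike and the remaining noise. Use $|B^\mu|\le1$, take the expectation, and apply Cauchy--Schwarz. This bounds the term by $\binom jm^{3/2}r^j$. Hence $|\Lambda(\Phi_0-\Phi_1)|\le\sum_{j\ge1}(3ar)^j$, and \eqref{eq:Lambda} gives $s=\Omega(1/a^2)$.
\end{proof}

\section{Conclusion}

We have determined the one-pass quantum space complexity of every Schatten norm up to logarithmic factors. Quantum memory saves a polynomial factor exactly when $p$ is an even integer larger than $2$. For the operator norm, it doubles the exponent of a subpolynomial approximation factor. Our operator norm bounds do not match when $\alpha$ is a fixed power of $n$, and we leave that range open. We also do not know whether the channel of Lemma~\ref{lem:convert}, and with it the whole algorithm, can be implemented in polynomial time.

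\begin{thebibliography}{99}\small
\bibitem{AMS} N. Alon, Y. Matias and M. Szegedy. The space complexity of approximating the frequency moments. \emph{J. Comput. Syst. Sci.}, 58, 1999.
\bibitem{AN} A. Andoni and H. L. Nguyen. Eigenvalues of a matrix in the streaming model. In \emph{SODA}, 2013.
\bibitem{BCWW} H. Buhrman, R. Cleve, J. Watrous and R. de Wolf. Quantum fingerprinting. \emph{Phys. Rev. Lett.}, 87, 2001.
\bibitem{CDNT} R. Cleve, W. van Dam, M. Nielsen and A. Tapp. Quantum entanglement and the communication complexity of the inner product function. In \emph{QCQC}, 1998.
\bibitem{DH} R. L. Dykstra and J. E. Hewett. Positive dependence of the roots of a Wishart matrix. \emph{Ann. Statist.}, 6, 1978.
\bibitem{FOW} M. Fanizza, R. O'Donnell and C. Wadhwa. Spectrum estimation is almost as hard as tomography. arXiv:2607.29680, 2026.
\bibitem{GKKRW} D. Gavinsky, J. Kempe, I. Kerenidis, R. Raz and R. de Wolf. Exponential separations for one-way quantum communication complexity, with applications to cryptography. In \emph{STOC}, 2007.
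\bibitem{GLWYZ} E. Gribelyuk, H. Lin, D. P. Woodruff, H. Yu and S. Zhou. Lifting linear sketches: optimal bounds and adversarial robustness. arXiv:2503.19629, 2025.
\bibitem{JLY} Jiang, Liu and Yu. Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams. Preprint, 2026.
\bibitem{Kal} J. Kallaugher. A quantum advantage for a natural streaming problem. In \emph{FOCS}, 2021.
\bibitem{KPV} J. Kallaugher, O. Parekh and N. Voronova. Exponential quantum space advantage for approximating maximum directed cut in the streaming model. In \emph{STOC}, 2024.
\bibitem{KR} S. Karlin and Y. Rinott. Classes of orderings of measures and related correlation inequalities I. \emph{J. Multivariate Anal.}, 10, 1980.
\bibitem{LeGall} F. Le Gall. Exponential separation of quantum and classical online space complexity. In \emph{SPAA}, 2006.
\bibitem{LNW} Y. Li, H. L. Nguyen and D. P. Woodruff. On sketching matrix norms and the top singular vector. In \emph{SODA}, 2014.
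\bibitem{LW} Y. Li and D. P. Woodruff. Tight bounds for sketching the operator norm, Schatten norms, and subspace embeddings. In \emph{APPROX/RANDOM}, 2016. arXiv:2202.09797.
\bibitem{LS} N. Linial and A. Shraibman. Lower bounds in communication complexity based on factorization norms. \emph{Random Structures Algorithms}, 34, 2009.
\bibitem{Mac} I. G. Macdonald. \emph{Symmetric Functions and Hall Polynomials}. Second edition, Oxford University Press, 1995.
\bibitem{Mon} A. Montanaro. The quantum complexity of approximating the frequency moments. \emph{Quantum Inf. Comput.}, 16, 2016.
\bibitem{NN} J. Nelson and H. L. Nguyen. Lower bounds for oblivious subspace embeddings. In \emph{ICALP}, 2014.
\bibitem{New} I. Newman. Private vs.\ common random bits in communication complexity. \emph{Inform. Process. Lett.}, 39, 1991.
\bibitem{Ver} R. Vershynin. Introduction to the non-asymptotic analysis of random matrices. In \emph{Compressed Sensing}, Cambridge University Press, 2012.
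\bibitem{WY} Y. Wu and P. Yang. Minimax rates of entropy estimation on large alphabets via best polynomial approximation. \emph{IEEE Trans. Inform. Theory}, 62, 2016.
\bibitem{Yang} L. F. Yang. Near-optimal bounds for sketching the Schatten norms. arXiv:2608.22247, 2026.
\end{thebibliography}

\end{document}
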